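\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\cd}{CD}
\DeclareMathOperator{\ncd}{NCD}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Curvature-dimension bounds and three-dimensional topology]{Curvature-dimension bounds and the topology of three-manifolds and static spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simply connected complete three-manifolds with nonnegative Bakry-\'Emery-Ricci curvature of synthetic dimension $N\le 1$ and $f$-complete weight, including the critical case $N=1$. They are $S^3$, $\R^3$, and warped products $\R\times S^2$. It follows that a globally hyperbolic static four-dimensional spacetime obeying the null energy condition is null incomplete unless its Cauchy surface is covered by $S^3$ or $\R^3$, or its universal cover splits. No asymptotic or generic condition is assumed. The same argument gives a theorem with no curvature hypothesis: a complete three-manifold in which every geodesic has conjugate points is covered by $S^3$ or $\R^3$. In particular, every complete metric on the Whitehead manifold has a geodesic without conjugate points.
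\end{abstract}

\maketitle

\section{Introduction}

\noindent Singularity theorems and splitting theorems convert the focusing of geodesics into global information, and some of that information is topological. The theorem of Gannon \cite{Gannon} and Lee \cite{Lee} is a familiar example. Such arguments usually work by producing a line in a covering space, so they detect ends and fundamental groups. They cannot distinguish $\R^3$ from the Whitehead manifold, which is contractible and has one end, and which occurs as the Cauchy surface of a spacetime diffeomorphic to $\R^4$ \cite{NC}. It is natural to ask whether focusing alone can tell the two apart.

For the Riemannian Ricci tensor much more is known. Schoen and Yau \cite{SY} proved that a complete open $3$-manifold with $\ric>0$ is diffeomorphic to $\R^3$. Liu \cite{Liu1} showed that if $\ric\ge0$ then it is $\R^3$ or its universal cover splits. Both proofs depend on the rigidity of stable minimal surfaces.

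The condition that arises in relativity is weaker. Given a function $f$ on an $n$-manifold and a \emph{synthetic dimension} $N\neq n$, the Bakry-\'Emery-Ricci tensor is
\begin{equation}\label{eq1.1}
\ric_f^N:=\ric+\hess f-\frac{df\otimes df}{N-n}\ .
\end{equation}
Extending work of Case \cite{Case}, Woolgar and Wylie \cite{WW} established the Lorentzian singularity and splitting theorems for this tensor up to the critical synthetic dimensions, which are $N=1$ for timelike and $N=2$ for null geodesics. The Riemannian splitting theorem also has critical dimension $N=1$ \cite{Wylie}. For a static spacetime, the null energy condition says exactly that the optical metric obeys $\ric^1_f\ge0$, with $f$ determined by the lapse.

Liu's theorem has been extended to $N=\infty$ with bounded $f$ \cite{Liu2}, to spectral Ricci bounds \cite{CS}, and, by a different method, to $\mathrm{RCD}(0,3)$ manifolds \cite{CMS}. There are also recent results under nonnegative scalar curvature \cite{YZ}. None of these covers the critical dimension, where stable weighted minimal surfaces need not be rigid and weighted volume can grow exponentially (Remark \ref{rem5.1}). For $N\le1$, the topological results that we know of concern ends, fundamental groups, and homology in codimension one \cite{Wylie, Lim}. In this paper we determine the universal cover.

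We use the following definitions, which are those of \cite{Wylie, WW} specialized to three space dimensions.

\begin{definition}\label{def1.1}
Let $(\Sigma,h)$ be a complete Riemannian $3$-manifold with a function $f$. It obeys $\cd(0,N)$ if $\ric_f^N\ge0$. It is \emph{$f$-complete} if $\int_0^\infty e^{-f(\sigma(t))}dt=\infty$ for every geodesic $\sigma$. This holds, for example, if $f$ is bounded above.
\end{definition}

\begin{definition}\label{def1.2}
A four-dimensional spacetime with a function $f$ obeys $\ncd(N)$ if $\ric^N_f(X,X)\ge0$ for all null $X$. It is \emph{null $f$-complete} if $\int e^{-f}d\lambda$ diverges at both ends of every inextendible null geodesic with affine parameter $\lambda$. For $f=0$ these are the null energy condition and null geodesic completeness.
\end{definition}

Our first theorem assumes only the existence of conjugate points. This is what a curvature-dimension bound and a generic condition provide in theorems of Hawking-Penrose type.

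\begin{theorem}\label{thm1.3}
Let $(\Sigma,h)$ be a complete Riemannian $3$-manifold in which every geodesic $\R\to\Sigma$ has a pair of conjugate points. Then the universal cover of $\Sigma$ is diffeomorphic to $S^3$ or $\R^3$.
\end{theorem}

It is classical that the hypothesis forces an open manifold to have one end \cite{GM}. Theorem \ref{thm1.3} says that it also excludes each of the uncountably many contractible open $3$-manifolds other than $\R^3$.

Under a weak curvature inequality, some geodesics may have no conjugate points. Only one further manifold then appears, and its metric splits.

\begin{theorem}\label{thm1.4}
Let $(\Sigma,h,f)$ be a complete $3$-manifold which obeys $\cd(0,N)$ for some $N\in[-\infty,1]\cup(3,\infty)$. If $N\in[-\infty,1]$, assume that it is $f$-complete. Then either
\begin{itemize}
\item[(i)] the universal cover of $\Sigma$ is diffeomorphic to $S^3$ or $\R^3$, or
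\item[(ii)] the universal cover is $\R\times S^2\ni(r,y)$, with $h=dr^2+e^{F(r)}h_0$ and $f=F(r)+G(y)$ for some metric $h_0$ on $S^2$. If $N\ne1$, then $F$ is constant.
\end{itemize}
\end{theorem}

The main case is $N=1$, which contains all of $N\in[-\infty,1]$. We include $N>3$ because the proof is the same. The critical case yields a singularity theorem with rigidity.

\begin{theorem}\label{thm1.5}
Let $M=\R\times\Sigma$ carry a static metric $g=-V^2dt^2+h$ for which the three-dimensional slices $t=\mathrm{const}$ are Cauchy surfaces. Let $f$ be independent of $t$. Suppose that $(M,g,f)$ obeys $\ncd(N)$ for some $N\in[-\infty,2]$ and is null $f$-complete. Then either
\begin{itemize}
\item[(i)] the universal cover of $\Sigma$ is diffeomorphic to $S^3$ or $\R^3$, or
\item[(ii)] the universal cover of $M$ is $\R^2\times S^2$, with
\[
e^{-f}g=e^{-G(y)}\left(e^{-F(r)}(-dt^2+dr^2)+h_0\right)
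\]
for some metric $h_0$ on $S^2$.
\end{itemize}
\end{theorem}

Thus, taking $f=0$, a static spacetime which obeys the null energy condition and has a contractible Cauchy surface other than $\R^3$ is null incomplete. There is no trapped surface, no assumption at infinity, and no condition on the energy density.

Passing to the universal cover is necessary: in contrast to the theorem of Schoen and Yau, $\R^2\times S^1$ admits a complete and $f$-complete structure with $\ric^1_f>0$ (Remark \ref{rem5.1}). We do not classify the possible quotients. Our proof also uses the symmetry of the optical distance, and we have not been able to extend it to stationary or time-dependent spacetimes.

The proofs use geodesics in place of minimal surfaces. We sweep out the manifold by the level sets of a Busemann function $b$. The difficulty is that $b$ need not be proper, even under positive Ricci curvature \cite{PW}, so Morse theory does not apply. Instead we show that horoballs have no compactly supported cohomology in degree one. This is a version for horoballs of the results of Sormani \cite{Sormani} and Shen and Sormani \cite{SS}. A theorem of Howie on equations over groups then implies that the complementary regions are simply connected. Finally, Dehn's lemma lets us enclose any finite graph in a ball, one level at a time, in the spirit of Palmeira's work on foliations by planes \cite{Palmeira}.

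Section 2 studies the critical points of Busemann functions. Section 3 contains the topological argument and the proof of Theorem \ref{thm1.3}. Theorem \ref{thm1.4} is proved in Section 4, and Theorem \ref{thm1.5} in Section 5.

\subsection{Conventions} Manifolds are connected, metrics and weights are smooth, and Riemannian geodesics have unit speed. As in \cite{WW}, the values $N=\pm\infty$ are identified, and mean that the last term of \eqref{eq1.1} is omitted. The surfaces that we use need not be smooth, but they are locally flat. By theorems of Moise and Bing they can be made polyhedral, and homeomorphic $3$-manifolds are diffeomorphic; see \cite{Moise}. For standard $3$-manifold topology we refer to \cite{Hempel}. We also use the Poincar\'e conjecture, proved by Perelman \cite{MT}.

\section{Busemann functions}

\noindent In this section and the next, $(\Sigma,h)$ is a complete, noncompact, simply connected $3$-manifold with distance $d$.

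\subsection{Rays and folds}

\begin{definition}\label{def2.1}
Let $b:\Sigma\to\R$ be $1$-Lipschitz.
\begin{itemize}
\item A \emph{$b$-ray} is a geodesic $\sigma:[0,\infty)\to\Sigma$ with $b(\sigma(t))=b(\sigma(0))+t$.
\item A \emph{fold} with centre $x$ is a geodesic $\sigma:\R\to\Sigma$ with $\sigma(0)=x$ and $b(\sigma(t))=b(x)+|t|$.
\item The function $b$ is of \emph{Busemann type} if a $b$-ray issues from every point and every set $Y_c:=\{b>c\}$ is connected.
\end{itemize}
\end{definition}

The Busemann function $b(x)=\lim_{t\to\infty}(t-d(x,\gamma(t)))$ of a ray $\gamma$ is of this type. Indeed, the asymptotes to $\gamma$ are $b$-rays, and $Y_c$ is the increasing union of the balls of radius $t-c$ about $\gamma(t)$.

Fix a function $b$ of Busemann type. Every $b$-ray is minimizing, and a limit of $b$-rays is a $b$-ray. Only one $b$-ray issues from an interior point of a $b$-ray, since a minimizing curve has no corner. Note also that $Y_c$ is unbounded and has closure $\{b\ge c\}$.

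Let $R_x\subset T_x\Sigma$ be the compact set of initial vectors of $b$-rays from $x$, and let $\sigma_v$ be the geodesic with initial vector $v$. For $v\in R_x$ and $T>0$, the support function
\[
b_{v,T}(y):=b(x)+T-d(y,\sigma_v(T))
\]
satisfies $b_{v,T}\le b$, with equality at $x$. It is smooth near $x$, with gradient $v$ at $x$. Taking $T$ below the injectivity radius, we obtain
\begin{equation}\label{eq2.1}
b(\exp_xw)\ge b(x)+\langle v,w\rangle-C|w|^2\qquad(v\in R_x)
\end{equation}
for small $w$, uniformly for $x$ in a compact set.

The next lemma is a simple analogue of the time delay theorem of Gao and Wald \cite{GW}.

\begin{lemma}\label{lem2.2}
If $\Sigma$ contains no line, then for every compact $K$ there is a compact $K'\supset K$ such that $b$-rays starting outside $K'$ miss $K$.
\end{lemma}

\begin{proof}
Otherwise there are $b$-rays meeting $K$ whose initial points diverge. Parametrized from points of $K$, they subconverge to a line.
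\end{proof}

\subsection{Critical points}
Following Grove and Shiohama \cite{GS}, we call $x$ \emph{critical} if $0$ lies in the convex hull of $R_x$, and \emph{regular} otherwise. The critical set is closed. On its complement, a partition of unity gives a smooth vector field $X$ with $\langle X,v\rangle>0$ for all $v\in R_x$. By \eqref{eq2.1}, $b$ increases strictly along the flow of $X$. Hence, near a regular point, $b$ and two first integrals of $X$ form a topological chart.

In particular, the regular points of $\{b=a\}$ form a locally flat surface. For a compact subset $A$ of this surface and small $\epsilon>0$, the flow defines an embedding
\begin{equation}\label{eq2.2}
A\times[a-\epsilon,a+\epsilon]\longrightarrow\Sigma
\end{equation}
under which $b$ is the second coordinate. We identify this product with its image.

\begin{definition}\label{def2.3}
A critical point $x$ is \emph{nondegenerate} if there are a $2$-plane $E\subset T_x\Sigma$ and a number $\delta>0$ such that
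\[
b(\exp_xw)\ge b(x)+\delta|w|^2
\]
whenever $|w|<\delta$ and $w$ makes an angle less than $\delta$ with $E$.
\end{definition}

\begin{lemma}\label{lem2.4}
A critical point $x$ is nondegenerate in each of the following cases.
\begin{itemize}
\item[(a)] $0=\sum\lambda_iv_i$ with $\lambda_i>0$, where the $v_i\in R_x$ span a space of dimension at least two.
\item[(b)] $x$ is the centre of a fold with a pair of conjugate points.
\end{itemize}
Consequently, every degenerate critical point is the centre of a fold without conjugate points.
\end{lemma}

\begin{proof}
In case (a), let $E$ be a plane in the span of the $v_i$. For a unit vector $w\in E$, the numbers $\langle v_i,w\rangle$ are not all zero and have weighted sum zero, so one of them is positive. By compactness, their maximum has a positive lower bound for unit vectors near $E$. Now apply \eqref{eq2.1}.

In case (b), let $\sigma_v$ be the fold, and choose $T$ so that $(-T,T)$ contains a conjugate pair. The index form $I$ of $\sigma_v|_{[-T,T]}$ is negative on some normal field $W$ vanishing at $\pm T$. Let $J$ be the broken Jacobi field which agrees with $W$ at $-T$, $0$ and $T$. Neither half of the fold has conjugate points, so $I(J,J)\le I(W,W)<0$. In particular $e:=J(0)\neq0$.

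The function $\psi=b_{v,T}+b_{-v,T}$ has $d\psi(x)=0$, and the second variation formula gives $\hess\psi(e,e)=-I(J,J)>0$. Since $b\ge\psi/2$ with equality at $x$, the required estimate holds for $w$ in a small cone about $\pm e$. Let $E$ be the span of $v$ and $e$. For the remaining $w$ near $E$, the ratio $|\langle v,w\rangle|/|w|$ is bounded below, and the estimate follows from \eqref{eq2.1} applied to $\pm v$.

Finally, if (a) fails at a critical point, then $R_x$ contains a pair $\pm v$, so $x$ is the centre of a fold.
\end{proof}

\begin{lemma}\label{lem2.5}
Let $x$ be a regular point or a nondegenerate critical point. Any two $b$-rays from $x$ are joined by a path in $Y_{b(x)}$ lying in an arbitrarily small neighborhood of $x$.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in R_x$. If $v_1\neq-v_2$, then on the segment from $\epsilon v_1$ to $\epsilon v_2$ we have $\langle v_1+v_2,w\rangle=\epsilon(1+\langle v_1,v_2\rangle)>0$. By \eqref{eq2.1}, the exponential of this segment lies in $Y_{b(x)}$ for small $\epsilon$.

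If $v_1=-v_2$, then $x$ is critical. Choose a unit vector $e\in E$ orthogonal to $v_1$, and consider the half circle $\epsilon(\cos\vartheta\,v_1+\sin\vartheta\,e)$, $0\le\vartheta\le\pi$. Its exponential lies in $Y_{b(x)}$, by Definition \ref{def2.3} for $\vartheta$ near $\pi/2$ and by \eqref{eq2.1} elsewhere.
\end{proof}

We next show that nondegenerate critical points form a small set. Part (i) is related to the Sard theorem for distance functions in dimension three; see \cite{Fu}. We say that a loop \emph{crosses a surface once} if it meets the surface at a single point, where it passes from one side to the other.

\begin{lemma}\label{lem2.6}
\begin{itemize}
\item[(i)] If all critical points are nondegenerate, then the regular values of $b$ are dense, and every finite piecewise smooth graph can be moved off the critical set by an ambient isotopy.
\item[(ii)] Let $Z\subset\{b=c\}$ be a closed set of nondegenerate critical points, each of which is a limit of points of $\{b\le c\}\setminus Z$. Let $S$ be a locally flat surface without boundary which is a closed subset of $\Sigma\setminus Z$. Then no loop in $\Sigma\setminus Z$ crosses $S$ once.
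\end{itemize}
\end{lemma}

\begin{proof}
Take a countable family of closed coordinate balls $D$ whose concentric half balls form a neighborhood basis. For each $D$, each nonzero rational linear function $\ell$ of its coordinates, and each positive integer $k$, let $P$ be the set of $x$ in the closed half ball such that
\begin{equation}\label{eq2.3}
b(y)\ge b(x)+\frac{|y-x|^2}{k}\quad\text{for all $y\in D$ with}\quad|\ell(y)-\ell(x)|<\frac{|y-x|}{k}\ .
\end{equation}
These countably many sets $P$ are compact, and they cover the nondegenerate critical points. For distinct $x,y\in P$, the first inequality in \eqref{eq2.3} cannot hold in both orders. Hence $|\ell(y)-\ell(x)|\ge|y-x|/k$, so $\ell$ is a bi-Lipschitz embedding of $P$ in $\R$.

(i) The critical set has Hausdorff dimension at most one, so a generic small isotopy moves a graph off it. At a critical point $x$, averaging \eqref{eq2.1} gives $b(y)\ge b(x)-Cd(x,y)^2$. For nearby critical points $x,y\in P$ we therefore have
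\[
|b(x)-b(y)|\le C'|\ell(x)-\ell(y)|^2 .
\]
So the critical values have measure zero.

(ii) Suppose that $\ell(Z\cap P)$ contains an interval, and take $x\in Z\cap P$ with $\ell(x)$ in its interior. Every $y$ near $x$ has $\ell(y)=\ell(x')$ for some $x'\in Z\cap P$. By \eqref{eq2.3}, either $y=x'\in Z$ or $b(y)>c$. This contradicts the hypothesis on $Z$.

Thus each compact set $Z\cap P$ has topological dimension at most zero, and by the countable sum theorem so does $Z$. Alexander duality gives
\[
H_2(\Sigma,\Sigma\setminus Z;\Z_2)\cong\check H^1_c(Z;\Z_2)=0 .
\]
Since $\Sigma$ is simply connected, $H_1(\Sigma\setminus Z;\Z_2)=0$. So every loop in $\Sigma\setminus Z$ has even intersection number with $S$.
\end{proof}

\section{The conjugate point theorem}

\noindent Theorems \ref{thm1.3} and \ref{thm1.4} will both follow from the next proposition.

\begin{proposition}\label{prop3.1}
Suppose that $\Sigma$ contains no line, and carries a function $b$ of Busemann type whose critical points are all nondegenerate. Then $\Sigma$ is diffeomorphic to $\R^3$.
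\end{proposition}

We assume these hypotheses throughout Sections 3.1 and 3.2. Having no line, $\Sigma$ has one end. Since it is simply connected, $H_2(\Sigma)\cong H^1_c(\Sigma)=0$, and so $\Sigma$ is contractible. An embedded sphere separates $\Sigma$, and one side is compact and simply connected. By the Poincar\'e conjecture that side is a ball. Thus $\Sigma$ is irreducible.

\subsection{Sublevel sets}
If $c$ is a regular value, then $\{b\le c\}$ and $\{b\ge c\}$ are $3$-manifolds with common boundary $\{b=c\}$. Neither they nor their boundary need be compact.

\begin{lemma}\label{lem3.2}
If $c$ is a regular value and $Y=\{b\ge c\}$, then $H^1_c(Y;\Z_2)=0$.
\end{lemma}

\begin{proof}
A class is represented by a double cover $q:\hat Y\to Y$ together with a section $s$ over $Y\setminus K$, where $K\subset Y$ is compact. We must find a global section which agrees with $s$ outside a compact set.

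A $b$-ray from a point of $Y$ stays in $Y$, and it stays outside $K$ after the fixed time $1+\max_Kb-c$. Call $\hat x\in\hat Y$ \emph{red} if some $b$-ray from $q(\hat x)$, lifted to start at $\hat x$, eventually lies in the image of $s$. Call it \emph{blue} if some such lift eventually lies in the other sheet. The red and blue sets are closed, they cover $\hat Y$, and the deck transformation exchanges them. Take $K'$ from Lemma \ref{lem2.2}. Over $Y\setminus K'$, the red set is the image of $s$ and the blue set is the other sheet. So the set of points with both colours is compact.

Suppose that this set is nonempty. Choose $\hat x$ in it so that $b$ is maximal at $x=q(\hat x)$. Over $Y_{b(x)}$ each point has only one colour, so the colour is locally constant there. Two $b$-rays from $x$ have lifts from $\hat x$ which are respectively red and blue. By Lemma \ref{lem2.5}, they are joined by a path in $Y_{b(x)}$ inside an evenly covered neighborhood of $x$. The lift of that path joins a red point to a blue point, which is a contradiction.

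The two colours are therefore disjoint, and the red set is the image of the desired section.
\end{proof}

To pass from homology to the fundamental group we use the following result. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\begin{theorem}[Howie, \cite{Howie1}]\label{thm3.3}
Let $\Gamma$ be locally indicable and let $\Phi$ be free. Suppose that the images of the elements $r_j\in\Gamma*\Phi$ in the abelianization of $\Phi$ are linearly independent. Then $\Gamma$ injects into $(\Gamma*\Phi)/\langle\!\langle r_j\rangle\!\rangle$.
\end{theorem}

The fundamental group of an orientable irreducible open $3$-manifold is locally indicable \cite{Howie2}. Indeed, the cover corresponding to a nontrivial finitely generated subgroup has a compact core \cite{Scott}. That cover is aspherical and noncompact, so the core has a boundary component of positive genus, and hence has positive first Betti number.

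\begin{lemma}\label{lem3.4}
If $c$ is a regular value, then every component of $\{b\le c\}$ is simply connected.
\end{lemma}

\begin{proof}
Write $\Omega=\{b\le c\}$, $Y=\{b\ge c\}$, and $L=\{b=c\}$. A sphere in the interior of $\Omega$ bounds a ball in $\Sigma$, and this ball misses the connected unbounded set $Y$. So the interior of each component of $\Omega$ is irreducible. By the Kurosh subgroup theorem, the free product $\Gamma$ of the fundamental groups of these components is locally indicable.

Triangulate $\Sigma$ with $L$ as a subcomplex. Since $Y$ is connected and noncompact, it deformation retracts onto a $2$-complex $Y'\supset L$, by collapsing its $3$-simplices from infinity as in \cite{Whitehead}. The complex $\Sigma'=\Omega\cup Y'$ is simply connected. By excision, Poincar\'e duality and Lemma \ref{lem3.2},
\[
H_2(\Sigma',\Omega;\Z_2)\cong H_2(Y,L;\Z_2)\cong H^1_c(Y;\Z_2)=0 .
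\]
The pair has no $3$-cells. A nonzero integral relative $2$-cycle could be divided by a power of two to give a nonzero class modulo two, so also $H_2(\Sigma',\Omega;\Z)=0$.

Choose edges of $Y'$ which join the components of $\Omega$ and the remaining vertices into a tree. This gives a presentation
\[
\pi_1(\Sigma')=(\Gamma*\Phi)/\langle\!\langle r_j\rangle\!\rangle ,
\]
where $\Phi$ is free on the other edges outside $\Omega$, and the $r_j$ are the boundaries of the $2$-cells outside $\Omega$. A linear relation among the $r_j$ in the abelianization of $\Phi$ gives a $2$-chain whose boundary is a cycle supported on $\Omega$ and the tree. Such a cycle contains no edge of the tree, so the chain is a relative cycle and therefore vanishes. By Theorem \ref{thm3.3}, $\Gamma$ injects into the trivial group.
\end{proof}

The next lemma is needed at critical levels as well as regular ones.

\begin{lemma}\label{lem3.5}
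Let $c\in\R$ and let $U$ be a component of $\{b<c\}$. The regular points of $\partial U$ form a connected surface, possibly empty.
\end{lemma}

\begin{proof}
Let $Z$ be the set of critical points in $\partial U$. Near a regular point of $\partial U$, the chart of Section 2.2 shows that $\partial U$ coincides with $\{b=c\}$, with $U$ on one side and $Y_c$ on the other. So $\partial U\setminus Z$ is a surface which is closed in $\Sigma\setminus Z$.

Suppose that $x$ and $y$ lie in different components of this surface. Both $U$ and $Y_c$ are connected, so there is a loop running from $x$ to $y$ through $U$ and returning through $Y_c$. It avoids $Z$ and crosses the component of $x$ once. Every point of $Z$ is a limit of points of $U$, so this contradicts Lemma \ref{lem2.6}(ii).
\end{proof}

\subsection{Enclosing a graph in a ball}
Let $c$ be a regular value. A \emph{$c$-ball} is a closed $3$-ball $B\subset\{b\le c\}$ which meets $\{b=c\}$ in a nonempty compact connected subsurface of $\partial B$, called its \emph{top}. The rest of $\partial B$ then consists of disjoint discs, properly embedded in $\{b\le c\}$.

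\begin{lemma}\label{lem3.6}
Let $U$ be a component of $\{b\le c\}$, let $B_1,\dots,B_k\subset U$ be disjoint $c$-balls with $k\ge0$, and let $A_0\subset\partial U$ be compact. Then there is a $c$-ball in $U$ which contains every $B_i$ and has $A_0$ in the interior of its top.
\end{lemma}

\begin{proof}
By Lemma \ref{lem3.5}, $\partial U$ is connected. Choose a compact connected surface $A\subset\partial U$ whose interior contains $A_0$ and the tops of the $B_i$. By Lemma \ref{lem3.4}, $U$ is simply connected. Hence no two closed curves in $\partial U$ have odd intersection number, and $A$ has genus zero.

The $B_i$ are cut off from $U$ by discs, so van Kampen's theorem shows that each component of $U\setminus\bigcup B_i$ is simply connected. By Dehn's lemma and an innermost disc argument, the boundary curves of $A$ bound disjoint properly embedded discs in $U\setminus\bigcup B_i$. Together with $A$, these discs form a sphere, which bounds a ball $B$ in $\Sigma$.

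The connected unbounded set $Y_c$ misses this sphere, so it lies outside $B$. The interior of $B$ therefore misses $\overline{Y_c}=\{b\ge c\}$, and $B$ is a $c$-ball in $U$ with top $A$. Each set $B_i\setminus\partial U$ is connected, misses the sphere, and contains points just below $A$. Hence $B_i\subset B$.
\end{proof}

\begin{lemma}\label{lem3.7}
Every finite connected piecewise smooth graph $C\subset\Sigma$ lies in a ball.
\end{lemma}

\begin{proof}
Suppose that $C$ lies in no ball. By Lemma \ref{lem2.6}(i) we may assume that it consists of regular points. Call a regular value $c$ \emph{good} if $C\cap\{b\le c\}$ is covered by finitely many disjoint $c$-balls. Regular values below $\min_Cb$ are good. Those above $\max_Cb$ are not, since $C$ is connected. Let $a$ be the supremum of the good values. It may be a critical value.

Each regular point of $\{b=a\}$ has a neighborhood in that level set which lies in $\partial U$ for exactly one component $U$ of $\{b<a\}$. So the compact set $C\cap\{b=a\}$ meets only finitely many such boundaries. By Lemma \ref{lem3.5}, in each of them we can choose a compact connected surface of regular points containing this part of $C$ in its interior. Let $A$ be the union of these surfaces. For small $\epsilon>0$ the product \eqref{eq2.2} is defined, and
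\begin{equation}\label{eq3.1}
C\cap\{|b-a|\le\epsilon\}\subset A\times[a-\epsilon,a+\epsilon]\ .
\end{equation}
Choose a good value $c\in(a-\epsilon,a]$ and a regular value $c'\in(a,a+\epsilon)$.

By Lemma \ref{lem3.6}, there are $c$-balls $B_1,\dots,B_k$, in distinct components of $\{b\le c\}$, which cover $C\cap\{b\le c\}$ and contain $A\times\{c\}$ in the interiors of their tops. Discard any that meet neither $C$ nor $A\times\{c\}$.

Each remaining $B_i$ meets $A\times\{c\}$. Otherwise, by \eqref{eq3.1}, $C\cap B_i$ would lie in $\{b<c\}$. It would then be nonempty, open and closed in $C$, giving $C\subset B_i$.

Moreover, $B_i$ meets only one component $A_i\times\{c\}$ of $A\times\{c\}$. This is because distinct components of $A$ border distinct components of $\{b<a\}$, while the connected set $B_i\cap\{b<a\}$ lies in just one of these.

Each set
\[
B_i\cup\left(A_i\times[c,c']\right)
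\]
is a ball with a collar attached along a subsurface of its boundary, so it is again a ball. It meets $\{b=c'\}$ in the connected surface $A_i\times\{c'\}$. These sets are thus disjoint $c'$-balls, and by \eqref{eq3.1} they cover $C\cap\{b\le c'\}$. So $c'>a$ is good, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1.3}}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Fix a smooth triangulation of $\Sigma$. Let $K$ be any compact connected $3$-dimensional submanifold which is a subcomplex, and let $C$ be its $1$-skeleton. By Lemma \ref{lem3.7}, $C$ lies in a ball $B$. Since $\Sigma\setminus B$ is simply connected, every loop outside $K\cup B$ is null-homotopic in $\Sigma\setminus C$.

Up to homotopy, $\Sigma\setminus C$ is obtained from $\Sigma\setminus K$ by attaching a graph, namely the dual $1$-skeleton of $K$. The inclusion $\Sigma\setminus K\to\Sigma\setminus C$ is therefore injective on fundamental groups, and the loop is null-homotopic in $\Sigma\setminus K$.

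Thus $\Sigma$ is simply connected at infinity. A contractible irreducible open $3$-manifold with this property is $\R^3$ \cite{Edwards, HP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
We may assume that $\Sigma$ is simply connected. If it is compact, it is $S^3$. Otherwise, let $b$ be the Busemann function of a ray. By hypothesis there is no line, and every fold has conjugate points. Lemma \ref{lem2.4} shows that all critical points are nondegenerate, so Proposition \ref{prop3.1} applies.
\end{proof}

\section{The splitting theorem for $N\in[-\infty,1]\cup(3,\infty)$}

\noindent We recall the weighted splitting theorems in dimension three.

\begin{theorem}[Wylie \cite{Wylie} for $N\le1$; Fang, Li and Zhang \cite{FLZ} for $N>3$]\label{thm4.1}
Under the hypotheses of Theorem \ref{thm1.4}, suppose that $\Sigma$ contains a line. Then $\Sigma=\R\times L$ with $h=dr^2+e^{F(r)}h_0$ and $f=F(r)+G(y)$, where $h_0$ is a metric on $L$. If $N\neq1$, then $F$ is constant.
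\end{theorem}

It remains to treat manifolds without lines. These may contain folds without conjugate points, which we will remove by changing the metric. Since $\ric^1_f\ge\ric^N_f$ for $N\in[-\infty,1]$, it is enough to consider $N=1$ and $N>3$.

\subsection{Conjugate pairs}
The following is a Riemannian form of the focusing lemmas in \cite[Section 2]{WW}.

\begin{lemma}\label{lem4.2}
Let $\sigma:\R\to\Sigma$ be a geodesic along which $\ric^N_f(\sigma',\sigma')>0$. Assume that $N>3$, or that $N=1$ and $\int e^{-f}dt$ diverges at both ends of $\sigma$. Then $\sigma$ has a pair of conjugate points.
\end{lemma}

\begin{proof}
Otherwise the Riccati equation $B'+B^2+R(\cdot,\sigma')\sigma'=0$ on the normal bundle has a symmetric solution on all of $\R$ \cite{Green}. Put $\theta_f=\tr B-f'$. Then
\[
\theta_f'\le-\ric(\sigma',\sigma')-f''-\tfrac12(\theta_f+f')^2 .
\]
For $N>3$, use $\frac12(\theta_f+f')^2\ge\frac{\theta_f^2}{N-1}-\frac{f'^2}{N-3}$ to get $\theta_f'<-\theta_f^2/(N-1)$. For $N=1$, put $z=e^f\theta_f$ and $ds=e^{-f}dt$. Then $s$ ranges over $\R$ and $dz/ds<-z^2/2$. Neither inequality has a solution defined on the whole line.
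\end{proof}

\subsection{Deforming the metric}
We use a weighted, noncompact version of a deformation of Ehrlich \cite{Ehrlich}. The idea of confining the negative curvature to a shrinking ball is taken from \cite{Liu1}.

\begin{lemma}\label{lem4.3}
Let $(\Sigma,h,f)$ be noncompact and satisfy the hypotheses of Theorem \ref{thm1.4}, with $N=1$ or $N>3$. Let $p\in\Sigma$. There are complete metrics $h_k\to h$ in $C^3_{\mathrm{loc}}$, with distances $d_k$, such that
\begin{itemize}
\item[(i)] the tensor $\ric^N_f$ of $h_k$ is positive definite outside the $h$-ball $B(p,1/k)$;
\item[(ii)] $|d_k-d|\le1/k$ on $\Sigma\times\Sigma$;
\item[(iii)] if $N=1$, then $\int e^{-f}dt$ diverges along every minimizing ray of $h_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $k$ and write $B=B(p,1/k)$. If $|du|\le1$, the conformal change formulas show that the tensor of the metric $e^{2u}h$ satisfies
\begin{equation}\label{eq4.1}
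\ric^N_f(e^{2u}h)\ge\ric^N_f(h)-\hess u-(\Delta u)h-Q|du|\,h\ ,\qquad Q:=1+3|df|\ .
\end{equation}

Exhaust $\Sigma$ by compact connected smooth domains $\Omega_i$ whose interiors contain $\overline B$. Let $\psi_i$ be a Morse function on $\Omega_i$ which is positive inside and vanishes on the boundary with nonzero gradient. After composing with a diffeomorphism, we may assume that all its critical points lie in $B$. Put $\beta_i=\chi(\psi_i)$ with $\chi(t)=e^{-\Lambda_i/t}$, and extend $\beta_i$ by zero. As $\Lambda_i\to\infty$, the ratio $\chi''/\chi'$ tends to infinity uniformly on $(0,\max\psi_i]$. So for large $\Lambda_i$,
\begin{equation}\label{eq4.2}
\hess\beta_i+(\Delta\beta_i)h\ge\left(\chi''|d\psi_i|^2-C_i\chi'\right)h>Q|d\beta_i|\,h
\end{equation}
on the interior of $\Omega_i$ minus $B$.

Set $u=-\sum\epsilon_i\beta_i$ with $\epsilon_i>0$, and $h_k=e^{2u}h$. Each $\beta_i$ has compact support. We can therefore choose the $\epsilon_i$ so that $u$ is smooth and its pointwise $C^3$ norm is below any prescribed positive continuous function. Take this bound to be at most $1/(2k)$. Then $h_k$ is complete, $e^{-u}\le2$, and (i) follows from \eqref{eq4.1} and \eqref{eq4.2}.

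Let $r=d(p,\cdot)$. Since $u\le0$, we have $d_k\le d$. An $h_k$-minimizing segment thus has $h_k$-length at most $2(i+1)$ inside $\{r\le i+1\}$. Its $h$-length exceeds its $h_k$-length by at most
\[
\sum_{i\ge0}2(i+1)\sup_{i\le r\le i+1}\left(e^{-u}-1\right).
\]
Making this sum at most $1/k$ gives (ii).

For (iii), by $f$-completeness and compactness there is $T_i$ such that $\int_0^{T_i}e^{-f}dt>2$ along every $h$-geodesic starting on $\{r=i\}$. Suppose that $u$ is small enough in $C^2$ on $\{i/2\le r\le i+2T_i\}$. By continuous dependence, the same integral then exceeds $1$ along every $h_k$-geodesic which starts on $\{r=i\}$ and stays in $\{r\ge i/2\}$. These annuli form a locally finite family, so we can impose all the smallness conditions at once.

By (ii), a minimizing ray $\sigma$ of $h_k$ has $r(\sigma(t))=t+O(1)$. For all large $i$ it therefore stays in $\{r\ge i/2\}$ after meeting $\{r=i\}$. Every tail of its integral exceeds $1$, which proves (iii).
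\end{proof}

\subsection{Folds through every point}
The deformation will be centred at a point lying on no fold. If there is no such point, it turns out that no deformation is needed. The next lemma uses no curvature assumption.

\begin{lemma}\label{lem4.4}
Let $\Sigma$ be complete, noncompact and simply connected, and let $b$ be of Busemann type. If every point lies on a fold, then all critical points of $b$ are nondegenerate.
\end{lemma}

\begin{proof}
Let $W$ be the closed set of centres of folds. A point outside $W$ is an interior point of a $b$-ray, so exactly one $b$-ray issues from it. Hence $W$ is the critical set.

Let $x\in W$ and $v\in R_x$. The fold through $\sigma_v(1)$ must be the geodesic $\sigma_v$. Its centre is $x$, since $b$ increases along $\sigma_v|_{[0,1]}$ and $x$ is not an interior point of a $b$-ray. So $R_x=-R_x$. Let $W_0\subset W$ be the set where $R_x$ is a single pair $\{\pm v\}$. By Lemma \ref{lem2.4}(a), the points of $W\setminus W_0$ are nondegenerate. We show that $W_0$ is empty.

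For nearby $y,z\in W$ and $v\in R_y$, apply \eqref{eq2.1} to $\pm v$ at $y$, and to an opposite pair at $z$. This gives
\begin{equation}\label{eq4.3}
|b(z)-b(y)|+|\langle v,\exp_y^{-1}z\rangle|\le C\,d(y,z)^2 .
\end{equation}
Suppose that $x\in W_0$, and take normal coordinates at $x$ in which $\pm v$ are vertical. Near $x$, every $b$-ray starts almost vertically, either upward or downward. By \eqref{eq4.3}, $W$ is near $x$ a Lipschitz graph over some subset of a horizontal disc.

Fix a small $\epsilon>0$. On a vertical segment from height $-\epsilon$ to $\epsilon$ close enough to the axis, the $b$-rays from the top point upward and those from the bottom point downward. Having an upward $b$-ray and having a downward $b$-ray are both closed conditions. So some point of the segment has both, and this point lies in $W$. Thus $W$ is near $x$ a Lipschitz graph over a whole disc. By \eqref{eq4.3}, $b$ is constant on this graph and every $b$-ray from it is orthogonal to its tangent cone. The graph therefore lies in $W_0$.

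We have shown that $W_0$ is a locally flat surface, open in $W$, on which $b$ is locally constant. Let $S$ be the component of $x$ in $W_0$, and let $c=b(x)$. The set $Z=\overline S\setminus S$ is closed and lies in $W\setminus W_0$, so it satisfies the hypotheses of Lemma \ref{lem2.6}(ii). Follow the fold from $\sigma_v(-1)$ to $\sigma_v(1)$, and return through the connected set $Y_c$. This loop avoids $Z$ and crosses $S$ once, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm1.4}}
We may assume that $\Sigma$ is simply connected. If it is compact, it is $S^3$. If it contains a line, then Theorem \ref{thm4.1} applies with $L$ a simply connected surface. For $L=\R^2$ we obtain (i), and for $L=S^2$ we obtain (ii).

Suppose now that $\Sigma$ is noncompact and contains no line, and that $N=1$ or $N>3$. Let $b$ be the Busemann function of a ray $\gamma$. If every point lies on a fold of $b$, then $\Sigma$ is diffeomorphic to $\R^3$ by Lemma \ref{lem4.4} and Proposition \ref{prop3.1}. So let $p$ be a point on no fold, and take the metrics $h_k$ of Lemma \ref{lem4.3}.

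For each $k$, the Arzel\`a-Ascoli theorem gives $t_j\to\infty$ such that
\[
b_k:=\lim_{j\to\infty}\left(t_j-d_k(\cdot,\gamma(t_j))\right)
\]
exists locally uniformly. This function is $1$-Lipschitz for $h_k$, and $|b_k-b|\le1/k$. Limits of $h_k$-minimizing segments to $\gamma(t_j)$ give a $b_k$-ray from every point. Each point of $\{b_k>c\}$ is joined by its $b_k$-ray to the connected subset $\{b>c+1\}$. Hence $b_k$ is of Busemann type for $h_k$.

If, for some $k$, the metric $h_k$ has no line and all critical points of $b_k$ are nondegenerate, then Proposition \ref{prop3.1} completes the proof. Otherwise, by Lemma \ref{lem2.4}, for each $k$ there is an $h_k$-geodesic $\sigma_k$ without conjugate points which is either a line or a fold of $b_k$. In both cases its two ends are minimizing rays. By Lemmas \ref{lem4.2} and \ref{lem4.3}, it must meet $B(p,1/k)$.

Parametrize $\sigma_k$ from a point of this ball. A subsequence converges to an $h$-geodesic $\sigma$ through $p$. If infinitely many $\sigma_k$ in this subsequence are lines, then $\sigma$ is a line. If not, then for large $k$ there are $\tau_k$ with
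\[
b_k(\sigma_k(t))=b_k(\sigma_k(\tau_k))+|t-\tau_k|\ .
\]
If the $\tau_k$ have a bounded subsequence, then $\sigma$ is a fold of $b$ through $p$. If $|\tau_k|\to\infty$, then $b\circ\sigma$ has constant slope $\pm1$, and $\sigma$ is a line. Each possibility has been excluded, so the proof is complete. \qed

\section{Static spacetimes}

\noindent We now reduce the Lorentzian theorem to the Riemannian one at the critical dimension.

\begin{proof}[Proof of Theorem \ref{thm1.5}]
Let $\hat h=V^{-2}h$ be the optical metric, and put $\hat f=f-2\log V$. The slices are Cauchy surfaces exactly when $\hat h$ is complete. Consider
\begin{equation}\label{eq5.1}
\tilde g:=e^{-f}g=e^{-\hat f}\left(-dt^2+\hat h\right).
\end{equation}
Let $X=\partial_t+e$ with $\hat h(e,e)=1$. We apply the conformal change formula for the Ricci tensor to each of the two expressions in \eqref{eq5.1}, as in \cite[Section 5]{WW}. Since $X$ is null, the multiples of the metric drop out, leaving
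\[
\left(\ric_g+\hess_gf+\tfrac12df\otimes df\right)(X,X)=\ric_{\tilde g}(X,X)=\left(\ric_{\hat h}+\hess_{\hat h}\hat f+\tfrac12d\hat f\otimes d\hat f\right)(e,e)\ .
\]
The left side is the spacetime tensor $\ric^2_f(X,X)$, which is nonnegative under $\ncd(N)$ for any $N\in[-\infty,2]$. The right side is $\ric^1_{\hat f}(e,e)$ for $\hat h$. So $(\Sigma,\hat h,\hat f)$ obeys $\cd(0,1)$.

Up to parametrization, the null geodesics of $g$ are the curves $t\mapsto(t,\sigma(t))$ with $\sigma$ a geodesic of $\hat h$. If $\lambda$ is a $g$-affine parameter, then $e^{-f}d\lambda$ and $e^{-\hat f}dt$ both define affine parameters for $\tilde g$. Null $f$-completeness of $(M,g)$ is therefore $\hat f$-completeness of $(\Sigma,\hat h)$.

Now apply Theorem \ref{thm1.4} with $N=1$. In its second alternative, $\hat h=dr^2+e^{F(r)}h_0$ and $\hat f=F(r)+G(y)$. Substituting in \eqref{eq5.1} gives (ii).
\end{proof}

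\begin{remark}\label{rem5.1}
The theorems would be false with $\Sigma$ in place of its universal cover, even under strict positivity. Let $h$ be the flat metric on $\Sigma=\R^2\times S^1$, let $\rho$ be the radius in $\R^2$, and take $V=\sqrt{1+\rho^2}$ and $f=0$. The eigenvalues of $\hess V$ are $V^{-3}$, $V^{-1}$ and $0$. For $X=V^{-1}\partial_t+e$ with $h(e,e)=1$, we have
\[
\ric_g(X,X)=V^{-1}\left(\Delta V-\hess V(e,e)\right)>0 .
\]
The optical metric is complete and $\hat f\le0$. So $\ric^1_{\hat f}>0$, and every geodesic of $\hat h$ has conjugate points, although $\pi_1(\Sigma)=\Z$.

The weighted area $e^{-\hat f}dA_{\hat h}$ is the flat area $dA_h$, so the planes $\R^2\times\{\mathrm{point}\}$ minimize it. The weighted volume of balls grows exponentially in the optical radius. This example shows why minimal surface rigidity and polynomial volume growth are unavailable at the critical dimension.
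\end{remark}

\end{document}
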